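\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\ddbar}{i\partial\overline\partial}
\newcommand{\db}{\overline\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rk}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Ricci-flat metrics on $\R^6$]{Ricci-flat metrics on $\R^6$ and the failure of higher-order estimates}
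\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinitely many complete Ricci-flat metrics on $\R^6$ that are uniformly equivalent to the Euclidean metric but are not flat. They are asymptotically conical and have holonomy $SO(6)$. Thus, in every dimension at least six, the Liouville theorem for Ricci-flat K\"ahler metrics has no Riemannian counterpart, and neither do the local and collapsing estimates that pass from a $C^0$ bound to higher-order bounds. The examples come from a general existence theorem for Ricci-flat metrics on small resolutions of nodal asymptotically conical Calabi-Yau threefolds whose exceptional curves are null-homologous. These resolutions admit no K\"ahler metrics. The sizes of the exceptional curves are set by periods of the holomorphic volume form.
\end{abstract}

\maketitle

\section{Introduction}

A Ricci-flat K\"ahler metric that is bounded above and below by a model metric obeys estimates of all orders. On a ball in $\C^m$ this goes back to Calabi and Yau. Hein and Tosatti \cite{HT,HT2} proved it for metrics that collapse the fibers of a holomorphic fibration. Their blowup method reduces the estimates to Liouville theorems, the most basic of which says that a Ricci-flat K\"ahler metric on $\C^m$ that is uniformly equivalent to the Euclidean metric is flat \cite{RS}.

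This last statement makes sense without a complex structure. If it were true for all Ricci-flat metrics, then a two-sided $C^0$ bound on any Einstein metric would bound its curvature, and one could hope to treat general collapsing Einstein metrics in the same way as Calabi-Yau metrics. In this paper we show that it is false.

\subsection{Uniformly Euclidean Ricci-flat metrics}
For a tensor $T$ on an end of a Riemannian cone with radius function $r$, we write $T=O(r^\mu)$ if $|\nabla^kT|=O(r^{\mu-k})$ for all $k\geq 0$. Our main result is the following.

\begin{theorem}\label{main}
For every odd integer $p\geq 3$ there is a complete Ricci-flat metric $g$ on $\R^6$ with holonomy $SO(6)$ such that, for some constant $C$,
\begin{equation}\label{unif}
C^{-1}g_{\R^6}\leq g\leq Cg_{\R^6}.
\end{equation}
More precisely, there are an Einstein metric $g_p$ on $S^5$ and an $\ve>0$ such that
\begin{equation}\label{asymp}
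g=dr^2+r^2g_p+O(r^{-\ve})\;\;\text{as}\;\;r=|x|\to\infty,\qquad
\frac{{\rm Vol}(S^5,g_p)}{{\rm Vol}(S^5,g_{\rm round})}=\frac{32(p+1)^3}{27p^2(p+2)^2}.
\end{equation}
\end{theorem}

The volume ratio strictly decreases to zero as $p\to\infty$, so no two of these metrics are homothetic. Taking products gives non-flat Ricci-flat metrics satisfying \eqref{unif} on $\R^n$ for every $n\geq 6$. After rescaling, we see that the Riemannian analog of the main theorem of \cite{HT} fails already at the level of $C^\alpha$, whatever the fiber is.

\begin{corollary}\label{cor1}
Let $n\geq 6$, let $B\subset\R^n$ be the unit ball, and let $(Y,g_Y)$ be a closed Ricci-flat manifold, possibly a point. Put $g_t=g_{\R^n}+e^{-t}g_Y$. There are Ricci-flat metrics $g_t^\bullet$ on $\R^n\times Y$ and a constant $C$ such that
$$C^{-1}g_t\leq g_t^\bullet\leq Cg_t\;\;\text{for all}\;\;t\geq 0,\qquad \lim_{t\to\infty}\|g_t^\bullet\|_{C^\alpha(B\times Y,g_0)}=\infty\;\;\text{for all}\;\;\alpha\in(0,1).$$
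Their Gromov-Hausdorff limit, based at a point of $\{0\}\times Y$, is a non-flat cone.
\end{corollary}

The last sentence shows that the failure is not due to a poor choice of coordinates. On closed manifolds, we find that the injectivity radius bound in Anderson's compactness theorem \cite{An} cannot be traded for a bi-Lipschitz bound.

\begin{corollary}\label{cor2}
Every closed Riemannian manifold $(M,g_0)$ of dimension $n\geq 6$ carries metrics $g_i$ with $C^{-1}g_0\leq g_i\leq Cg_0$ and $|\Ric(g_i)|\leq C$ whose Gromov-Hausdorff limit has a non-flat tangent cone.
\end{corollary}

\begin{rk}
For $n\leq 4$ a Ricci-flat metric on $\R^n$ that is uniformly equivalent to $g_{\R^n}$ is flat. This is clear for $n\leq 3$. For $n=4$ the metric is ALE by \cite{BKN,CN}, its group at infinity is trivial, and the Bishop-Gromov theorem applies. We leave open the one remaining dimension, $n=5$. Our examples also say nothing about metrics with holonomy $G_2$ or ${\rm Spin}(7)$.
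\end{rk}

\subsection{Ricci-flat metrics on non-K\"ahler small resolutions}
The manifold $\R^6$ will appear as a small resolution of a nodal affine threefold. The existence theorem that we need holds in the following setting. Let $(\cC,g_\cC)$ be the three-dimensional node with its Ricci-flat K\"ahler cone metric (Section \ref{s:conifold}).

\begin{definition}\label{def}
A \emph{nodal asymptotically conical Calabi-Yau threefold of rate $\nu>0$} is a connected complex threefold $X$, smooth except for nodes $p_1,\ldots,p_k$ ($k\geq1$), with a Ricci-flat K\"ahler metric $g$ and a nonzero parallel $(3,0)$-form $\Omega$ on its smooth part $X^*$, such that:
\begin{itemize}
\item[(1)] a neighborhood of each $p_j$ is biholomorphic to a neighborhood of the vertex of $\cC$, and there $g-g_\cC=O(r^\delta)$ for some $\delta>0$;
\item[(2)] the complement of a compact set is diffeomorphic to the infinite end of a Riemannian cone $(\cC_\infty,g_\infty)$ with closed connected link $L_\infty$, and there $g-g_\infty=O(r^{-\nu})$.
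\end{itemize}
\end{definition}

A small resolution $\hat X\to X$ replaces each $p_j$ by a rational curve $E_j$, in one of two ways, and $\Omega$ extends to $\hat X$. If $b_2(\hat X)=b_3(\hat X)=0$, then $\Omega=d\beta_0$ on $\hat X$, and the \emph{periods}
\begin{equation}\label{period}
\Pi_j=\int_{E_j}\beta_0
\end{equation}
do not depend on $\beta_0$. Such an $\hat X$ has no K\"ahler metric because the $E_j$ are null-homologous.

\begin{theorem}\label{glue}
Let $X$ be a nodal asymptotically conical Calabi-Yau threefold of rate $\nu>1$. Assume that some small resolution of $X$ has $b_2=b_3=0$ and that all of its periods $\Pi_j$ are nonzero. Then there are a small resolution $\hat X$, an $\ve>0$, and complete Ricci-flat metrics $\hat g_t$ on $\hat X$ for all small $t>0$, with $\hat g_t-g_\infty=O(r^{-\ve})$ at infinity. As $t\to0$, $\hat g_t$ converges to $g$ on compact subsets of $X^*$, and near each $E_j$ the metric $t^{-2}\hat g_t$ converges, after a dilation, to a Candelas-de la Ossa metric. If $\hat X$ is simply connected, then $\hat g_t$ has holonomy $SO(6)$.
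\end{theorem}

\subsection{Previous work}
In the K\"ahler case the Liouville theorem of \cite{RS} was extended to cylinders in \cite{He,LLZ}. For general Ricci-flat metrics it holds if the constant in \eqref{unif} is close to $1$, by Anderson's gap theorem \cite{An}. Cones over the non-round Einstein metrics on spheres of \cite{Bo,BGK,CS} satisfy \eqref{unif}, but they are singular at the vertex. They show that singularities of $L^\infty$ Einstein metrics need not be removable (cf.\ \cite{AS}), and leave open whether smooth metrics can develop such singularities. Theorem \ref{main} smooths out infinitely many of the cones of \cite{CS} without creating any topology.

Complete non-flat Calabi-Yau metrics on $\C^m$, $m\geq3$, with Euclidean volume growth were found by Li \cite{Li}, Conlon-Rochon \cite{CR1} and Sz\'ekelyhidi \cite{Sz}. They cannot satisfy \eqref{unif} in any coordinates, because they have rescaled pointed limits that are not contractible. On $\C^3$, an asymptotically conical Calabi-Yau metric with smooth link is flat by a theorem of Li-Zhou \cite{LZ}.

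K\"ahler desingularizations of conical singularities were constructed by gluing in \cite{Cha,ArS}. On non-K\"ahler conifold transitions one usually gives up the Einstein equation and looks for balanced metrics \cite{FLY,GS}. Gluing for the Einstein equation itself is obstructed in general \cite{Bi,Oz}. The idea of removing obstructions by moving the data at infinity is due to Biquard \cite{Bi}, in the asymptotically hyperbolic case. There the data form an infinite-dimensional space. Here the cone at infinity is fixed and only finitely many modes are available, so we have to exhibit the one that works.

\subsection{Overview of the proofs}
The Candelas-de la Ossa metric differs from $g_\cC$ to leading order by a harmonic $(1,1)$-form $s\eta_0$ of size $r^{-2}$, where $|s|$ is proportional to the area of the exceptional curve. To glue it into $X$ one needs a harmonic $(1,1)$-form on $X^*$ with this singularity at each node. If $X$ were compact, an integration by parts would show that such a form is closed, which is impossible if $E_j$ is null-homologous. The same is true on our $X$ for forms that decay faster than $r^{-2}$. A harmonic form that decays more slowly need not be closed, and its differential is then a harmonic $3$-form.

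There is a natural candidate for this $3$-form. Let $U$ be a function on $X^*$ that is asymptotic to $r^2/2$ at infinity and satisfies $\tr\,\nabla^2U=6$. Then
$$\Theta=\Omega-\tfrac13\mathcal L_{\nabla U}\Omega$$
is closed and coclosed, decays like $r^{-\nu}$, and has the same periods as $\Omega$. (Such a function was used in \cite{BH} to produce the scaling deformation of an ALE space.) If $\nu>1$, we can pair $\Theta$ with every element of the obstruction space. This shows that all obstructions vanish to leading order when the signed area of $E_j$ is proportional to ${\rm Re}(e^{i\theta}\Pi_j)$, for any fixed angle $\theta$. This is Proposition \ref{key}, the main point of the paper. A degree argument then removes the obstructions exactly.

To obtain $\R^6$ we take $X=\{uv=f(z,w)\}$, where $\{f=0\}$ is a nodal plane curve parametrized by $\C$. Then $X$ has one $3$-cycle for each node, and in a small resolution these cycles cancel against the exceptional curves.

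\subsection{Organization of the paper}
Section \ref{s:prelim} recalls the local model and the linear theory on conical ends. Section \ref{s:linear} describes the obstruction space, and Theorem \ref{glue} is proved in Section \ref{s:glue}. In Section \ref{s:nodal} we construct Calabi-Yau metrics on our nodal threefolds. Theorem \ref{main} and its corollaries are deduced in Section \ref{s:R6}.

\section{The local model and linear theory on conical ends}\label{s:prelim}

Throughout, $\Delta=dd^*+d^*d$ is the Hodge Laplacian and $\Delta_L$ is the Lichnerowicz Laplacian on symmetric $2$-tensors. A tensor on a cone is \emph{homogeneous of rate $\mu$} if it equals $r^\mu e$ with $e$ parallel along the rays.

\subsection{The node and its small resolutions}\label{s:conifold}
Let $\cC=\{x_1x_2=x_3x_4\}\subset\C^4$, $r=|x|^{2/3}$ and $\omega_\cC=\frac12\ddbar r^2$. The link is $L\cong S^2\times S^3$. Put $\xi=r\partial_r$. The Reeb field $J\xi$ generates the rotations $x\mapsto e^{3i\theta/2}x$, so its flow has period $4\pi/3$.

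The punctured cone is a $\C^*$-bundle over $\mathbb{CP}^1\times\mathbb{CP}^1$. If $\ell=\log|x|^2$, then $\ddbar\ell=\vartheta_1+\vartheta_2$, where the $\vartheta_i$ are the Fubini-Study forms of the factors. The form $\eta_0=\vartheta_1-\vartheta_2$ is closed and primitive of type $(1,1)$, hence coclosed. It has rate $-2$ and is the pullback of a harmonic generator of $H^2(L,\R)$. The tensor $h_0=\eta_0(\cdot,J\cdot)$ is trace-free and divergence-free.

For $s\in\R$ define $y=y(\ell)>|s|$ by $(y-|s|)^2(y+2|s|)=e^{2\ell}/27$, and put
$$\omega_s=y(\vartheta_1+\vartheta_2)+s\eta_0+y'\,i\partial\ell\wedge\db\ell.$$
Then $\omega_0=\omega_\cC$, and $\omega_s^3=\omega_\cC^3$ because $(y^2-s^2)y'$ is independent of $s$. For $s\neq0$ these are the metrics $g_s$ of Candelas-de la Ossa \cite{CdO}. They extend to complete metrics with holonomy $SU(3)$ on a small resolution $N$ of $\cC$, which is determined by the sign of $s$. For a fixed sign they depend smoothly on $s$, and the dilation $r\mapsto tr$ pulls $g_{t^2s}$ back to $t^2g_s$. Since $y=r^2/3+O(s^2r^{-2})$,
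\begin{equation}\label{cdo}
g_s=g_\cC+sh_0+O(s^2r^{-4})\quad\text{for}\quad r^2\geq|s|.
\end{equation}
The manifold $N$ is an $\R^4$-bundle over $S^2$. In particular $H^3(N)=0$, and $H^2(N)\to H^2(L)$ is an isomorphism.

\subsection{Linear theory}
Let $M$ be $N$, or $X^*$ for some $X$ as in Definition \ref{def}. On a Ricci-flat cone of dimension $6$, each of $\Delta$ and $\Delta_L$ has the form
\begin{equation}\label{sep}
-\nabla_{\partial_r}^2-5r^{-1}\nabla_{\partial_r}+r^{-2}\Box,
\end{equation}
where $\Box$ is elliptic and self-adjoint on the link. The \emph{model solutions} are $r^\mu e$ with $\Box e=\mu(\mu+4)e$, and also $r^{-2}(\log r)e$ if $\mu=-2$. The real parts of these $\mu$ form a discrete set of \emph{exceptional} weights. The link has positive Ricci curvature, so its first Betti number is zero. By Lichnerowicz's eigenvalue estimate, the Laplacian on functions has no exceptional weights in $(-4,0)\cup(0,1)$.

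Let $C^{k,\alpha}_{\mu,\mu'}$ be the usual weighted H\"older space of tensors of size $r^\mu$ at the nodes and $r^{\mu'}$ at infinity. On $N$ the first weight is omitted. We use four standard facts. For (L1) see \cite[Ch.~12]{Be}, and for (L2) and (L3) see \cite{LM,Ma}.
\begin{itemize}
\item[(L1)] Hermitian symmetric $2$-tensors correspond to real $(1,1)$-forms, and anti-Hermitian ones correspond to primitive $(2,1)$-forms by contraction with $\Omega$. These parallel identifications take $\Delta_L$ to $\Delta$. On $1$-forms and $(2,0)$-forms, $\Delta=\nabla^*\nabla$.
\item[(L2)] For nonexceptional weights, $\Delta$ and $\Delta_L$ are Fredholm from $C^{2,\alpha}_{\mu,\mu'}$ to $C^{0,\alpha}_{\mu-2,\mu'-2}$. The image is the $L^2$-annihilator of the kernel in $C^{2,\alpha}_{-4-\mu,-4-\mu'}$.
\item[(L3)] Consider an end on which the metric differs from the cone metric by $O(r^{\pm\delta})$. Let $\Delta_Lh=0$ and $h=O(r^\mu)$. Let $\tilde\mu$ be a nonexceptional weight expressing faster decay, with $|\tilde\mu-\mu|\leq\delta$. Then $h=O(r^{\tilde\mu})$ modulo model solutions with rates between $\mu$ and $\tilde\mu$.
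\item[(L4)] If $\psi=d\beta$ is a $q$-form with $\psi=O(r^\mu)$ on an end and $\mu\neq-q$, then on this end $\beta$ is the sum of an exact form, the pullback of a harmonic form on the link, and a form that is $O(r^{\mu+1})$. This follows by integrating along the rays.
\end{itemize}

\section{The obstruction space}\label{s:linear}

In this section and the next, $X$ is as in Theorem \ref{glue}. We may assume that $\nu<2$. Since the $E_j$ have real codimension $4$, every small resolution has the same $H^2$ as $X^*$, and the exact sequence of the pair turns our hypothesis into
\begin{equation}\label{top}
H^2(X^*,\R)=0,\quad\text{and a closed $3$-form on $X^*$ that is exact near the nodes is exact.}
\end{equation}
Fix $0<\ve<\min\{\delta/2,\nu-1,1/2\}$ such that, for $\Delta_L$, the weight $-\ve$ is not exceptional on $\cC_\infty$, and $-2$ is the only exceptional weight on $\cC$ in $[-2-\ve,-2+\ve]$.

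\subsection{Vanishing lemmas}

\begin{lemma}\label{bochner}
Let $\nabla^*\nabla T=0$. Then $T=0$ in each of the following cases.

{\rm (1)} $T$ is homogeneous of rate $\mu\in(-4,0)$ on $\cC$.

{\rm (2)} $T$ is defined on $X^*$, tends to zero at infinity, and is $O(r^\mu)$ at the nodes for some $\mu>-4$.
\end{lemma}

\begin{proof}
By Kato's inequality $|T|$ is subharmonic. In case (1), integration over the link gives $\mu(\mu+4)\int_L|T|\geq0$. In case (2), take $-4<\tilde\mu<\min\{\mu,0\}$. Near a node, $r^{\tilde\mu}$ is superharmonic on some set $\{r\leq r_0\}$. Comparing $|T|$ with $\max_{r=r_0}|T|+cr^{\tilde\mu}$ and letting $c\to0$, we get $|T|\leq\max_{r=r_0}|T|$ on this set. Hence $|T|$ attains its maximum on $X^*$, so it is constant, so it is zero.
\end{proof}

\begin{lemma}\label{exact}
Let $\psi$ be an exact and coclosed form of degree $2$ or $3$ on $M$. If $\psi=O(r^{-2+\ve})$ at the nodes and $\psi=O(r^{\mu})$ at infinity for some $\mu<-3$, then $\psi=0$.
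\end{lemma}

\begin{proof}
Write $\psi=d\beta$. Then $\int|\psi|^2$ is a limit of integrals of $\beta\wedge*\overline\psi$ over level sets of $r$. These do not change if we add an exact form to $\beta$ on an end. The links have $b_1=0$, so by (L4) we may assume that $\beta=O(r^{-2})$ on each end. The integrals are then $O(r^{1+\ve})$ at the nodes and $O(r^{\mu+3})$ at infinity.
\end{proof}

\begin{lemma}\label{cone}
Let $\psi\neq0$ be a $2$-form or a primitive $(2,1)$-form on $\cC$ that is closed, coclosed, and homogeneous of rate $\mu\in[-3,-2]$. Then either $\psi$ is a multiple of $\eta_0$, or $\psi$ is a $3$-form of rate $-3$ whose class in $H^3(L,\C)$ is nonzero.
\end{lemma}

\begin{proof}
Let $\psi$ be a $2$-form. The $1$-form $\iota_\xi\psi$ has differential $(\mu+2)\psi$, and it is coclosed because $\xi$ is a gradient. So it is harmonic of rate $\mu+1$, and it vanishes by Lemma \ref{bochner}. Hence $\mu=-2$ and $\psi$ is the pullback of a harmonic form on $L$.

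Let $\psi$ be a primitive $(2,1)$-form. Consider a nonzero Fourier component $\psi_m$ of $\psi$ under the Reeb flow, so that $\mathcal L_{J\xi}\psi_m=im\psi_m$ with $m\in\frac32\mathbb Z$. The contraction $A=\iota_{\xi+iJ\xi}\psi_m$ has type $(2,0)$ and $dA=(\mu+3-m)\psi_m$. Thus $\db A$ is a multiple of $\psi_m$, and $\Delta A=2\db{}^*\db A=0$. By Lemma \ref{bochner}, $A=0$. Therefore $m=\mu+3\in[0,1]$, which forces $m=0$ and $\mu=-3$. Now $\psi=\psi'+r^{-1}dr\wedge\psi''$ for closed forms $\psi',\psi''$ on $L$. Since $*\psi=\pm i\psi$, we have $\psi''=\pm i*_L\psi'$. So $\psi'$ is a nonzero harmonic form.
\end{proof}

\begin{lemma}\label{critical}
The model solutions of $\Delta_L$ on $\cC$ with ${\rm Re}\,\mu=-2$ are spanned by $h_0$ and $(\log r)h_0$.
\end{lemma}

\begin{proof}
By (L1) we may work with $(1,1)$-forms and primitive $(2,1)$-forms. Let $\Box e=ce$, and let $\psi=r^{-2}\chi(\log r)e$ with $\chi\in C^\infty_c(\R)$. Then \eqref{sep} gives
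$$\int_\cC(|d\psi|^2+|d^*\psi|^2)=\|e\|_{L^2(L)}^2\int_\R\big((\chi')^2+(c+4)\chi^2\big).$$
Let $\chi$ equal $1$ on a long interval, with transitions of fixed shape. As the length tends to infinity, we see that $c\geq-4$, so all rates are real. We also see that if $c=-4$, then $r^{-2}e$ is closed and coclosed. Now apply Lemma \ref{cone}.
\end{proof}

\begin{proposition}\label{surjN}
On $N$, the operator $\Delta_L:C^{2,\alpha}_{-2+\ve}\to C^{0,\alpha}_{-4+\ve}$ is surjective.
\end{proposition}

\begin{proof}
By (L1) and (L2), we must show that a $(1,1)$-form or primitive $(2,1)$-form $\psi=O(r^{-2-\ve})$ with $\Delta\psi=0$ vanishes. We can integrate by parts, since the boundary terms are $O(r^{-2\ve})$. So $\psi$ is closed and coclosed. It is also exact: $H^3(N)=0$, and the periods of a $2$-form with this decay tend to zero at infinity.

By (L3), either $\psi=O(r^\mu)$ for some $\mu<-3$, or $\psi$ has a nonzero homogeneous leading term with rate in $[-3,-2)$. Such a term is closed, coclosed and of the same type as $\psi$. By Lemma \ref{cone} it would give $\psi$ a nonzero period, which is impossible. Hence Lemma \ref{exact} applies.
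\end{proof}

\subsection{The cokernel on the nodal threefold}
By (L2), the cokernel of $\Delta_L$ acting on $C^{2,\alpha}_{-2+\ve,-\ve}(X^*)$ is dual to
$$\cK=\{\kappa:\ \Delta_L\kappa=0,\ \kappa=O(r^{-2-\ve})\text{ at the nodes},\ \kappa=O(r^{-4+\ve})\text{ at infinity}\}.$$
This is the obstruction space. By (L3) and Lemma \ref{critical}, every $\kappa\in\cK$ satisfies
\begin{equation}\label{expansion}
\kappa=(a_j(\kappa)+b_j(\kappa)\log r)h_0+O(r^{-2+\ve})\quad\text{near }p_j.
\end{equation}

\begin{proposition}\label{coker}
Every $\kappa\in\cK$ is Hermitian and divergence-free. If $b_j(\kappa)=0$ for all $j$, then $\kappa=0$.
\end{proposition}

\begin{proof}
The anti-Hermitian part of $\kappa$ corresponds to a harmonic $3$-form, which is $O(r^{-2+\ve})$ at the nodes by \eqref{expansion}. Integrating by parts, we find that it is closed and coclosed. Its periods over small links tend to zero, so it is exact by \eqref{top}. It vanishes by Lemma \ref{exact}.

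Thus $\kappa$ corresponds to a harmonic $(1,1)$-form $\eta$. The $1$-form $d^*\eta$ is harmonic, decays at infinity, and is $O(r^{-3-\ve})$ at the nodes. By Lemma \ref{bochner}, $d^*\eta=0$. This says that $\kappa$ is divergence-free, and it gives
\begin{equation}\label{deta}
d*d\eta=0,\qquad d\eta=b_j\,r^{-1}dr\wedge\eta_0+O(r^{-3+\ve})\quad\text{near }p_j.
\end{equation}
Suppose that all $b_j$ vanish. Then the boundary integrals of $\eta\wedge*d\eta$ tend to zero, so $d\eta=0$. By \eqref{top}, $\eta$ is exact. Its periods near the nodes show that all $a_j$ vanish, and then $\eta=0$ by Lemma \ref{exact}.
\end{proof}

We now bring in the periods. By (L4), near $p_j$ the primitive $\beta_0$ of $\Omega$ satisfies
\begin{equation}\label{beta0}
\beta_0=\pi_j\eta_0+O(r)+(\text{exact}),\qquad\pi_j\in\C.
\end{equation}
Let $S\subset L$ be a $2$-cycle homologous to $E_j$. Integrating \eqref{beta0} over $\{r\}\times S$ and letting $r\to0$ gives $\Pi_j=\pi_j\int_S\eta_0$. So $\pi_j\neq0$, and we can fix an angle $\theta$ such that
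\begin{equation}\label{zeta0}
\zeta_j^0={\rm Re}(e^{i\theta}\pi_j)\neq0\quad\text{for all }j.
\end{equation}

\begin{proposition}\label{key}
For every $\kappa\in\cK$ we have $\sum_jb_j(\kappa)\zeta_j^0=0$.
\end{proposition}

\begin{proof}
Let $\rho$ be a smooth positive function on $X^*$ that equals $r$ on the ends. Then $\Delta(\rho^2/2)+6$ is $O(r^\delta)$ at the nodes and $O(r^{-\nu})$ at infinity. By (L2) and Lemma \ref{bochner}, the Laplacian on functions maps $C^{2,\alpha}_{-\ve,2-\nu}$ onto $C^{0,\alpha}_{-2-\ve,-\nu}$. So there is a function $U$ with
$$\tr\,\nabla^2U=6,\qquad U=O(r^{-\ve})\text{ at the nodes},\qquad\nabla^2U-g=O(r^{-\nu})\text{ at infinity}.$$

Since $\Omega$ is parallel, $\mathcal L_{\nabla U}\Omega$ is obtained by letting the endomorphism $\nabla^2U$ act on $\Omega$. The Hermitian part of $\nabla^2U$ multiplies $\Omega$ by its complex trace, which is $3$. The anti-Hermitian part produces a primitive $(2,1)$-form. Therefore
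$$\Theta=\Omega-\tfrac13\mathcal L_{\nabla U}\Omega=d\big(\beta_0-\tfrac13\iota_{\nabla U}\Omega\big)$$
is a closed primitive $(2,1)$-form, and hence it is coclosed. It is $O(r^{-2-\ve})$ at the nodes and $O(r^{-\nu})$ at infinity. Put $\psi={\rm Re}(e^{i\theta}\Theta)$ and $\beta={\rm Re}(e^{i\theta}(\beta_0-\frac13\iota_{\nabla U}\Omega))$, so that $\psi=d\beta$. By \eqref{beta0} and (L4), modulo exact forms,
\begin{equation}\label{beta}
\beta=\zeta^0_j\eta_0+O(r^{-1-\ve})\text{ near }p_j,\qquad\beta=O(r^{1-\nu})\text{ at infinity}.
\end{equation}

Let $\eta$ be the $(1,1)$-form of $\kappa$ and let $X_R=\{R^{-1}\leq\rho\leq R\}$. Both $*\psi$ and $*d\eta$ are closed, so Stokes' theorem gives
\begin{equation}\label{stokes}
\int_{\partial X_R}\eta\wedge*\psi=\int_{X_R}\langle d\eta,\psi\rangle=\int_{\partial X_R}\beta\wedge*d\eta.
\end{equation}
On the left, the nodes contribute $O(R^{-1+2\ve})$ and infinity contributes $O(R^{1+\ve-\nu})$. Both tend to zero, the second because $\nu>1+\ve$. On the right we may use \eqref{beta}, since exact terms do not contribute. Infinity again gives $O(R^{1+\ve-\nu})$. By \eqref{deta}, the contribution of $p_j$ tends to $-b_j\zeta_j^0\int_L\eta_0\wedge*_L\eta_0$. The proposition follows.
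\end{proof}

\section{Ricci-flat metrics on non-K\"ahler small resolutions}\label{s:glue}

We now prove Theorem \ref{glue}. After rescaling $g$, we may assume that the charts at the nodes are disjoint and contain $\{r\leq2\}$, that $\rho=r$ on these sets, and that $\rho\geq1$ elsewhere. Let $\hat X$ be the small resolution given by the signs of the $\zeta_j^0$. Let $D\subset\R^k$ be a small closed ball centered at $\zeta^0$ on which no coordinate vanishes. Fix a cutoff function $\chi$ that is $0$ on $[0,1]$ and $1$ on $[2,\infty)$.

For $\zeta\in D$ and small $t>0$, define a metric on $\hat X$ by
\begin{equation}\label{approx}
g_{t,\zeta}=g_\cC+\chi(r/t)(g-g_\cC)+(1-\chi(r))(g_{t^2\zeta_j}-g_\cC)
\end{equation}
in the $j$-th chart, and by $g_{t,\zeta}=g$ elsewhere. On $\{r\leq t\}$ it equals $g_{t^2\zeta_j}$, so it extends across $E_j$. Put
$$\rho_t=\max\{\rho,t\},\qquad\mathsf w=\rho_t^{-2+\ve}\text{ where }\rho\leq1,\qquad\mathsf w=\rho^{-\ve}\text{ where }\rho\geq1.$$
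At scale $\rho_t$ the metrics $g_{t,\zeta}$ have uniformly bounded geometry. Using $g_{t,\zeta^0}$, let $\mathcal X$ be the $C^{2,\alpha}$ space of symmetric $2$-tensors with weight $\mathsf w$, and let $\mathcal Y$ be the $C^{0,\alpha}$ space with weight $\mathsf w\rho_t^{-2}$. Thus $\|h\|_{\mathcal X}$ is the supremum of $\mathsf w^{-1}$ times the scale-invariant $C^{2,\alpha}$ norm of $h$ at scale $\rho_t$. Constants below are independent of $t$ and $\zeta$.

Let $\kappa_1,\ldots,\kappa_m$ be a basis of $\cK$. Choose smooth tensors $\sigma_1,\ldots,\sigma_m$ with compact support in $X^*$ such that $\int\langle\sigma_i,\kappa_l\rangle=\delta_{il}$. We write $\delta$ for minus the divergence, $\delta^*$ for its adjoint, and $B=\delta+\frac12d\,\tr$ for the Bianchi operator. The linearization of $\Ric$ is $\frac12\Delta_L-\delta^*B$. Hence
\begin{equation}\label{Phi}
\Phi(h):=\Ric(g_{t,\zeta}+h)+\delta^*_{g_{t,\zeta}+h}B_{g_{t,\zeta}}h=\Ric(g_{t,\zeta})+\tfrac12\Delta_Lh+Q(h),
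\end{equation}
where $Q$ vanishes to second order at $h=0$. We first solve $\Phi(h)=0$ modulo the $\sigma_i$, and then choose $\zeta$.

\subsection{Solving modulo the obstruction space}\

\medskip\noindent{\bf Claim 1.} We have $\|\Ric(g_{t,\zeta})\|_{\mathcal Y}\leq Ct^2$.

\medskip\noindent\emph{Proof of Claim 1.} The Ricci tensor vanishes except on the annuli $\{t\leq r\leq2\}$. There, $A=g_{t^2\zeta_j}-g_\cC$ is $O(t^2r^{-2})$ and $A'=g-g_\cC$ is $O(r^\delta)$. The metrics $g_\cC$, $g_\cC+A$ and $g_\cC+A'$ are Ricci-flat, so on $\{2t\leq r\leq1\}$ Taylor's formula gives
$$\Ric(g_\cC+A+A')=O(t^2r^{\delta-4}).$$
The same bound holds on $\{t\leq r\leq2t\}$, where $g_{t,\zeta}-g_{t^2\zeta_j}=O(t^\delta)$, and on $\{1\leq r\leq2\}$, where $g_{t,\zeta}-g=O(t^2)$. Since $\delta\geq\ve$, the claim follows.\hfill$\Box$

\medskip\noindent{\bf Claim 2.} If $D$ and $t$ are small, then the operator
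$$P:\mathcal X\oplus\R^m\to\mathcal Y,\qquad P(h,\lambda)=\tfrac12\Delta_L^{g_{t,\zeta}}h-\sum\lambda_i\sigma_i,$$
has a uniformly bounded right inverse $G$ that depends continuously on $\zeta$.

\medskip\noindent\emph{Proof of Claim 2.} In norm, $P$ is Lipschitz in $\zeta$, uniformly in $t$. So it suffices to treat $\zeta=\zeta^0$. By the choice of the $\sigma_i$, the corresponding operator on $(X^*,g)$ has a bounded right inverse $G_0$. By Proposition \ref{surjN} and scaling, $\frac12\Delta_L$ on $(N,g_{t^2\zeta^0_j})$ has a right inverse $G_j$ that is uniformly bounded from weight $\max\{r,t\}^{-4+\ve}$ to weight $\max\{r,t\}^{-2+\ve}$.

Given $f\in\mathcal Y$, use $\chi(r/\sqrt t)$ to write $f=f_0+\sum_{j\geq1}f_j$, where $f_0$ is supported in $\{\rho\geq\sqrt t\}$ and $f_j$ in the $j$-th set $\{r\leq2\sqrt t\}$. Choose cutoffs $\chi_0,\chi_j$ that are functions of $\log r/\log t$, equal $1$ on these supports, and are supported in $\{\rho\geq t^{3/4}\}$ and $\{r\leq t^{1/4}\}$ respectively. If $G_0f_0=(h,\lambda)$, put
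$$\tilde Gf=\Big(\chi_0h+\sum_{j\geq1}\chi_jG_jf_j,\ \lambda\Big).$$
Then $\tilde G$ is uniformly bounded. The scale-invariant derivatives of the cutoffs are $O(|\log t|^{-1})$. On the support of $\chi_0$ the metric differs from $g$ by $O(t^{1/2})$, and on the support of $\chi_j$ it differs from $g_{t^2\zeta_j^0}$ by $O(t^{\delta/4})$. Hence $\|P\tilde G-{\rm Id}\|\to0$, and we take $G=\tilde G(P\tilde G)^{-1}$.\hfill$\Box$

\medskip
Since $\sup\mathsf w=t^{-2+\ve}$, we have
$$\|Q(h)-Q(h')\|_{\mathcal Y}\leq Ct^{-2+\ve}(\|h\|_{\mathcal X}+\|h'\|_{\mathcal X})\|h-h'\|_{\mathcal X}$$
whenever $\|h\|_{\mathcal X}$ and $\|h'\|_{\mathcal X}$ are small compared to $t^{2-\ve}$. Consider the map $f\mapsto-\Ric(g_{t,\zeta})-Q(h)$, where $(h,\lambda)=Gf$. By Claims 1 and 2, it is a contraction, with constant $O(t^\ve)$, of a ball of radius $Ct^2$ in $\mathcal Y$. We obtain $h=h(t,\zeta)$ and $\lambda=\lambda(t,\zeta)$, continuous in $\zeta$, with
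\begin{equation}\label{solved}
\Phi(h)=\sum\lambda_i\sigma_i,\qquad\|h\|_{\mathcal X}+|\lambda|\leq Ct^2.
\end{equation}
In particular $h$ is $O(t^\ve)$ in the scale-invariant $C^{2,\alpha}$ norm. The equation is therefore elliptic, $h$ is smooth, and Schauder estimates give the same weighted bounds for all derivatives.

\subsection{Removing the obstructions}\

\medskip\noindent{\bf Claim 3.} As $t\to0$, uniformly on $D$,
$$t^{-2}\lambda_i(t,\zeta)\to\Lambda_i(\zeta):=-\tfrac12\|h_0\|^2_{L^2(L)}\sum_jb_j(\kappa_i)\zeta_j.$$

\noindent\emph{Proof of Claim 3.} Consider any sequence along which $t\to0$ and the parameters converge to some $\zeta\in D$. By \eqref{solved}, after passing to a subsequence, $t^{-2}\lambda\to\lambda^\infty$ and $t^{-2}h\to h^\infty$ locally smoothly on $X^*$, where $h^\infty\in C^{2,\alpha}_{-2+\ve,-\ve}$. By \eqref{cdo} and \eqref{approx}, $t^{-2}(g_{t,\zeta}-g)$ converges to the tensor $h_\zeta$ that equals $\zeta_j(1-\chi(r))h_0$ in the $j$-th chart and vanishes elsewhere. Dividing \eqref{solved} by $t^2$, we get
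$$\tfrac12\Delta_Lh_\zeta-\delta^*Bh_\zeta+\tfrac12\Delta_Lh^\infty=\sum\lambda_i^\infty\sigma_i\quad\text{on }(X^*,g).$$

Pair this with $\kappa_i$. The third term gives zero by (L2). Since $h_0$ is trace-free and divergence-free for $g_\cC$, we have $Bh_\zeta=O(r^{-3+\delta})$. So we may integrate the second term by parts, and it gives zero by Proposition \ref{coker}. For the first term, Green's formula and \eqref{expansion} yield
$$\int\langle\Delta_Lh_\zeta,\kappa_i\rangle=\sum_j\lim_{r_0\to0}\int_{r=r_0}\big(\langle\nabla_{\partial_r}h_\zeta,\kappa_i\rangle-\langle h_\zeta,\nabla_{\partial_r}\kappa_i\rangle\big)=-\|h_0\|^2_{L^2(L)}\sum_jb_j(\kappa_i)\zeta_j.$$
Thus $\lambda^\infty=\Lambda(\zeta)$.\hfill$\Box$

\medskip
The linear map $\Lambda:\R^k\to\R^m$ is surjective, because its transpose is injective by Proposition \ref{coker}. By Proposition \ref{key}, $\Lambda(\zeta^0)=0$. Let $V$ be a complement to $\ker\Lambda$. On the $m$-ball $D\cap(\zeta^0+V)$, the map $\Lambda$ has degree $\pm1$ about $0$ and vanishes only at $\zeta^0$. By Claim 3, for every small $t$ there is a point $\zeta(t)$ of this ball with $\lambda(t,\zeta(t))=0$, and $\zeta(t)\to\zeta^0$. Put
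$$\hat g_t=g_{t,\zeta(t)}+h(t,\zeta(t)).$$

\noindent{\bf Claim 4.} The metric $\hat g_t$ is Ricci-flat.

\medskip\noindent\emph{Proof of Claim 4.} We use the maximum principle argument of \cite{FLW}. With $W=B_{g_{t,\zeta(t)}}h$, and all other operators taken with respect to $\hat g_t$, we have $\Ric+\delta^*W=0$. Applying the Bianchi operator gives $\nabla^*\nabla W=\Ric(W)$. Since $\Ric(W,W)=-\frac12\langle W,d|W|^2\rangle$, it follows that
$$-\Delta|W|^2-\langle W,d|W|^2\rangle=2|\nabla W|^2\geq0.$$
As $W$ tends to zero at infinity, the maximum principle gives $W=0$.\hfill$\Box$

\medskip
The asymptotics and the convergence statements in Theorem \ref{glue} follow from \eqref{approx} and \eqref{solved}.

Finally, let $\hat X$ be simply connected, and suppose that the holonomy of $\hat g_t$ is not $SO(6)$ along a sequence $t\to0$. By the theorems of de Rham and Berger, $\hat g_t$ has a parallel tensor of length one that is either a trace-free symmetric $2$-tensor or a $2$-form. After rescaling at $E_1$, a subsequence converges to a nonzero parallel tensor on $N$. Since $N$ has holonomy $SU(3)$, the limit is a multiple of the K\"ahler form. So for small $t$ we have a closed $2$-form on $\hat X$ with nonzero integral over $E_1$. This contradicts $b_2(\hat X)=0$, and Theorem \ref{glue} is proved.\hfill$\Box$

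\section{Calabi-Yau metrics on nodal affine threefolds}\label{s:nodal}

Fix an odd integer $p\geq3$ and put $q=p+2$. Let $\Gamma\subset\C^2$ be the image of the immersion
\begin{equation}\label{curve}
\C\ni s\mapsto(z,w)=(s^q+s,\,s^p).
\end{equation}
Two parameters $s\neq s'$ have the same image if and only if $s'=\varpi s$ for a $p$-th root of unity $\varpi\neq1$ and $s^{p+1}=-1/(1+\varpi)$. Here $s$ determines $\varpi$, so there are $(p^2-1)/2$ double points and no triple points. At a double point the two branches have tangent vectors $(qz-(q-1)s,pw)$ and $(qz-(q-1)s',pw)$ with $w\neq0$, so they are transverse. Thus $\Gamma$ is a nodal curve. Its equation is
$$f(z,w)=\prod_{s^p=w}(z-s^q-s)=0,$$
and $X=\{uv=f(z,w)\}\subset\C^4$ is smooth except for one node over each node of $\Gamma$. It carries the holomorphic volume form $\Omega=u^{-1}du\wedge dz\wedge dw$.

Since $2p>q$ and $2q>p$, a theorem of Collins-Sz\'ekelyhidi \cite{CS} gives a Ricci-flat K\"ahler cone metric $\omega_\infty=\frac12\ddbar r^2$ on $\cC_\infty=\{uv=z^p-w^q\}$, for which $(u,v,z,w)$ have weights
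\begin{equation}\label{weights}
\frac{3}{2(p+q)}(pq,pq,2q,2p).
\end{equation}

\begin{proposition}\label{nodal}
The variety $X$ with the form $\Omega$ is a nodal asymptotically conical Calabi-Yau threefold of rate $5/4$, with cone $\cC_\infty$ at infinity.
\end{proposition}

We obtain the metric as a limit from the smoothings $X_\tau=\{uv=f(z,w)+\tau\}$, $0<|\tau|\ll1$. Similar limits are studied in \cite{CGT,CR2}. The behavior at the nodes comes from the following known result. Its first part is due to Donaldson-Sun \cite{DS}. For the second, the tangent cone is $(\cC,g_\cC)$ by \cite{HS,LWX}, and the rate is given by Chiu-Sz\'ekelyhidi's extension \cite[Theorem 1.1]{ChS} of \cite{HS}, in the case of a smooth link.

\begin{theorem}\label{known}
Let $Z$ be a noncollapsed pointed Gromov-Hausdorff limit of complete Ricci-flat K\"ahler manifolds with $\ddbar$-exact K\"ahler forms. Then $Z$ is a normal complex space, whose holomorphic functions are locally the limits of holomorphic functions, and so are locally Lipschitz. If a point of $Z$ is a three-dimensional node, then in some holomorphic chart at this point the limit metric is $g_\cC+O(r^\delta)$ for some $\delta>0$.
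\end{theorem}

\begin{proof}[Proof of Proposition \ref{nodal}]
Let $\Omega_\tau,\Omega_\infty$ be given by the same formula as $\Omega$, and put $dV_\tau=i\Omega_\tau\wedge\overline\Omega_\tau$. Scale $r$ so that $\omega_\infty^3=i\Omega_\infty\wedge\overline\Omega_\infty$. Unless we say otherwise, constants are independent of $\tau$.

By \eqref{weights}, the terms of $f+\tau-(z^p-w^q)$ have weight at least $3(q-1)/(p+q)=3/2$ below that of $z^p-w^q$. Apply Ehresmann's theorem to the intersections of the dilates of $X_\tau$ with the unit sphere, and dilate back. This identifies the end of $X_\tau$ with the end of $\cC_\infty$, smoothly in $\tau$, in such a way that $\Omega_\tau-\Omega_\infty$ and $J_\tau-J_\infty$ are $O(r^{-3/2})$. We write $\{r\leq R\}$ for the complement of $\{r>R\}$ in $X_\tau$.

On $X_\tau$ we thus have $(\frac12\ddbar r^2)^3=(1+O(r^{-3/2}))dV_\tau$. The weight $3/4$ is not exceptional for functions on $\cC_\infty$, so solving one Poisson equation on the cone gives a function $\phi=\phi_\tau=r^2/2+O(r^{3/4})$ with
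$$\tilde\omega:=\ddbar\phi=\omega_\infty+O(r^{-5/4}),\qquad\tilde\omega^3=e^FdV_\tau,\qquad F=O(r^{-5/2}).$$
Fix $R_0$ so large that on $\{r\geq R_0\}$ we have $\phi>0$, $\tilde\omega>0$, and
\begin{equation}\label{R0}
i\partial\phi\wedge\db\phi\leq\tfrac65\phi\,\tilde\omega,\qquad\tr_{\tilde\omega}\ddbar r^{-1/2}\leq-C^{-1}r^{-5/2}.
\end{equation}
For a constant $A>\max_{r=R_0}\phi$, the function $\hat\phi=\max\{\phi,A\}$ extends by $A$ to a plurisubharmonic function on $X_\tau$. Regularize the maximum and add a small multiple of a cutoff of the Euclidean potential of $\C^4$. This gives a strictly plurisubharmonic function equal to $\phi$ near infinity. By \cite[Theorem 2.1]{CH}, the Monge-Amp\`ere equation on an asymptotically conical K\"ahler threefold with data $O(r^\mu)$, $-6<\mu<-2$, has a solution that is $O(r^{\mu+2})$. So $X_\tau$ carries a K\"ahler form
$$\omega_\tau=\ddbar\vp_\tau,\qquad\omega_\tau^3=dV_\tau,\qquad\vp_\tau-\phi=O(r^{-1/2}),$$
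where for now the last bound may depend on $\tau$.

\medskip\noindent{\bf Claim 1.} We have $|\vp_\tau-\phi|\leq Cr^{-1/2}$ on $\{r\geq R_0\}$ and $|\vp_\tau|\leq C$ on $\{r\leq R_0\}$.

\medskip\noindent\emph{Proof of Claim 1.} By the arithmetic-geometric mean inequality, $\tr_{\tilde\omega}\ddbar(\vp_\tau-\phi)\geq-Cr^{-5/2}$. Let $M_\tau$ be the maximum of $(\vp_\tau-\phi)_+$ on $\{r=R_0\}$. By \eqref{R0} and the maximum principle,
$$\vp_\tau-\phi\leq(M_\tau+C)(r/R_0)^{-1/2}.$$
Since $\vp_\tau$ is plurisubharmonic, its maximum on $\{r\leq4R_0\}$ is attained on the boundary. Hence $M_\tau\leq\frac12M_\tau+C$, which gives both upper bounds.

For the lower bounds, call a continuous plurisubharmonic function a \emph{subsolution} if its Monge-Amp\`ere measure is at least $dV_\tau$. For $R\geq1$ put
$$\phi_R=\phi+R^2-R^2(1+\phi/R^2)^{-1/4},\qquad\gamma=\tfrac14(1+\phi/R^2)^{-5/4}.$$
Then $\phi_R\leq\frac54\phi$, and $\phi_R\to\frac54\phi$ locally uniformly as $R\to\infty$. By \eqref{R0}, the eigenvalues of $\ddbar\phi_R$ with respect to $\tilde\omega$ are $1+\gamma$, $1+\gamma$, and a number that is at least $1-\gamma/2$. Their product is at least $1+\gamma$, and $\gamma\geq C^{-1}\min\{1,(R/r)^{5/2}\}$. So there is an $R_1$ such that on $\{r\geq R_1\}$ we have $\hat\phi=\phi$, and $\frac98\phi$ and all $\phi_R$ with $R\geq R_1$ are subsolutions.

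Next, let $d(x)$ be the distance from $x\in\C^4$ to the set of nodes of $X$. Let $\psi$ be the sum of $\log(1+|x|^2)$ and a small multiple of $d^{4/3}$, cut off near the nodes. Then $\psi$ is plurisubharmonic, and $\ddbar\psi\geq C^{-1}d^{-2/3}\omega_{\C^4}$ on bounded sets. The nodes are nondegenerate critical points of $uv-f$, and they are the only critical points with small critical value. Hence $dV_\tau\leq Cd^{-2}\omega_{\C^4}^3$ on $\{r\leq2R_1\}$. For large $K$ it follows that
$$\phi'=\tfrac98\hat\phi+K\psi+K$$
is a subsolution on all of $X_\tau$, and that $\phi'>\frac54\phi$ on $\{r=R_1\}$. Since $\psi$ grows logarithmically, we can choose $R_2>R_1$, and then $R$, such that $\phi'<\frac65\phi<\phi_R$ on $\{r=R_2\}$.

The function that equals $\phi'$ on $\{r\leq R_1\}$, $\max\{\phi',\phi_R\}$ on $\{R_1\leq r\leq R_2\}$, and $\phi_R$ on $\{r\geq R_2\}$ is a subsolution. It is asymptotic to $\vp_\tau+R^2$ at infinity, so by the comparison principle it lies below $\vp_\tau+R^2$. This gives both lower bounds.\hfill$\Box$

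\medskip
For $r$ large, rescale a ball of radius comparable to $r$ to unit size. There $\phi$ differs by $O(r^{-5/2})$ from a local exact solution, by the implicit function theorem, and from $\vp_\tau$, by Claim 1. Savin's small perturbation theorem \cite{Sa} and Schauder estimates then give $\vp_\tau-\phi=O(r^{-1/2})$ with all derivatives, uniformly in $\tau$.

By Bochner's formula, $\tr_{\omega_\tau}\omega_{\C^4}$ is subharmonic. Its boundary values on $\{r\leq R\}$ are controlled for large $R$, so
\begin{equation}\label{lip}
\omega_{\C^4}\leq C_R\,\omega_\tau\quad\text{on }\{r\leq R\}.
\end{equation}
Together with the Monge-Amp\`ere equation, this bounds $\omega_\tau$ above and below away from the nodes. The local estimates for Ricci-flat K\"ahler metrics \cite[Proposition 2.1]{HT} now apply. Along a sequence $\tau\to0$, the $\vp_\tau$ converge locally smoothly on $X^*$ to a function $\vp$ that is bounded near the nodes. The metric $g$ defined by $\ddbar\vp$ is Ricci-flat, makes $\Omega$ parallel, and satisfies $g-g_\infty=O(r^{-5/4})$.

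Pass to a pointed Gromov-Hausdorff limit $Z$ of $(X_\tau,\omega_\tau)$, with base points converging to a point of $X^*$. By Theorem \ref{known}, the following claim finishes the proof.

\medskip\noindent{\bf Claim 2.} The natural embedding of $X^*$ into $Z$ extends to a biholomorphism $X\cong Z$.

\medskip\noindent\emph{Proof of Claim 2.} By \eqref{lip}, the inclusions $X_\tau\subset\C^4$ converge to a holomorphic map $H:Z\to X$. By smooth convergence, $H$ is an isomorphism over $X^*$. The sets $\{r\leq R\}$ have bounded volume, by Stokes' theorem. All unit balls in $X_\tau$ have volume bounded below, by the Bishop-Gromov theorem, since the cone at infinity is fixed. So these sets have bounded diameter, and $H$ is proper.

Let $f_1,\ldots,f_l$ embed a neighborhood of a point of $H^{-1}(p_j)$ into $\C^l$. These functions are Lipschitz, so $\vp-c\sum|f_a|^2$ is plurisubharmonic off $H^{-1}(p_j)$ for some $c>0$. Since $\vp$ is bounded and $Z$ is normal, $\vp$ extends across $H^{-1}(p_j)$ as a bounded strictly plurisubharmonic function. By the maximum principle, the compact analytic set $H^{-1}(p_j)$ is finite. So $H$ is finite and bimeromorphic, and it is an isomorphism because $X$ is normal.
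\end{proof}

\section{The case of $\R^6$}\label{s:R6}

Let $X$ be as in Section \ref{s:nodal}.

\begin{proposition}\label{topology}
Every small resolution $\hat X$ of $X$ is contractible, and all of its periods $\Pi_j$ are nonzero.
\end{proposition}

\begin{proof}
The circle acts on $X$ by $(u,v)\mapsto(e^{i\theta}u,e^{-i\theta}v)$. Near a node, $X=\{uv=ab\}$, where $a,b$ define the two branches of $\Gamma$. Up to exchanging $a$ and $b$, the exceptional curve has the affine coordinate $u/a=b/v$. So the action lifts to $\hat X$ and rotates $E_j$ with weight one, and the two branches of $\Gamma$ pass through the two poles of $E_j$. The fixed set $\Sigma\subset\hat X$ is therefore the normalization $\C$ of $\Gamma$, and the action is free off $\Sigma$.

The functions $z$, $w$ and $|u|^2-|v|^2$ identify $X/S^1$ with $\C^2\times\R$. The map $\hat X/S^1\to X/S^1$ only collapses the arcs $E_j/S^1$, so $\hat X/S^1$ is acyclic. Hence $H^*(\hat X/S^1,\Sigma;\mathbb Z)=0$, and the Gysin sequence gives $H^*(\hat X,\Sigma;\mathbb Z)=0$. Thus $\hat X$ is acyclic. The set $\{u\neq0\}\cong\C^*\times\C^2$ is the complement of a divisor in $\hat X$, so $\pi_1(\hat X)$ is cyclic. It is therefore trivial, and $\hat X$ is contractible.

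Let $T$ be the generator of the action, so that $\iota_T\Omega=i\,dz\wedge dw$. By averaging, choose an invariant primitive $\beta_0$ of $\Omega$. Then $\iota_T\beta_0+iz\,dw$ is closed, so it equals $dF$ for some function $F$ on $\hat X$. Along $E_j$ we have $dF=\iota_T\beta_0$, and along $\Sigma$ we have $dF=iz\,dw$. Let $s,s'\in\Sigma$ be the poles of $E_j$. Since $E_j$ is swept out by rotating a meridian,
$$\Pi_j=\pm2\pi(F(s')-F(s))=\pm2\pi i\int_s^{s'}z\,dw.$$
At the node, $s^p=(s')^p=w$ and $(s')^q-s^q=-(s'-s)$. Using \eqref{curve}, we find
$$\int_s^{s'}z\,dw=pw\left(\frac{(s')^q-s^q}{p+q}+\frac{s'-s}{p+1}\right)=\frac{pw(s'-s)}{2p+2}\neq0.$$
This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{nodal} and \ref{topology}, Theorem \ref{glue} applies to $X$. It gives a contractible small resolution $\hat X$ with a complete Ricci-flat metric of holonomy $SO(6)$ that equals $g_\infty+O(r^{-\ve})$ at infinity.

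For large $R$, the set $\{r\leq R\}\subset\hat X$ is a compact contractible $6$-manifold. Its boundary $L_\infty$ is the link of an isolated hypersurface singularity in $\C^4$, so it is simply connected \cite{Mi2}. By Smale's theorem \cite[\S9]{Mi1}, $\{r\leq R\}$ is diffeomorphic to a closed ball. Adjusting this diffeomorphism on a collar and extending it radially, we identify $\hat X$ with $\R^6$ so that $g_\infty=dr^2+r^2g_p$ outside a ball, with $r=|x|$. This gives the asymptotics in \eqref{asymp}, and these imply \eqref{unif}.

For a hypersurface Calabi-Yau cone, the volume ratio is the weighted degree divided by the product of the weights \cite{GMSY}. By \eqref{weights} this is $4(p+q)^3/(27p^2q^2)$, which is the number in \eqref{asymp}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $g$ be as in Theorem \ref{main}, and let $g^{(t)}$ be the metric on $\R^6$ with coefficients $g_{ab}(e^tx)$. It is isometric to $e^{-2t}g$ and satisfies \eqref{unif} with the same constant. Put
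$$g_t^\bullet=g^{(t)}+g_{\R^{n-6}}+e^{-t}g_Y.$$
As $t\to\infty$, $g^{(t)}$ converges locally smoothly on $\R^6\setminus\{0\}$ to $g_\infty=dr^2+r^2g_p$. The coefficients of $g_\infty$ are homogeneous of degree zero and are not all constant, so they do not extend continuously to the origin. By the Ascoli-Arzel\`a theorem, the $C^\alpha$ norms are not bounded along any sequence $t\to\infty$. The Gromov-Hausdorff limit is $\cC_\infty\times\R^{n-6}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Embed $T^{n-6}\times\{r\leq3\}$ in a coordinate ball of $M$, where $\{r\leq3\}\subset\R^6$ and $T^{n-6}$ is a flat torus. On this set put
$$g_i=(1-\chi(r))(g_{T^{n-6}}+g^{(i)})+\chi(r)g_0,$$
and put $g_i=g_0$ elsewhere. These metrics are uniformly equivalent to $g_0$. They are Ricci-flat on $\{r\leq1\}$ and converge smoothly on its complement, so their Ricci curvature is bounded. Along $\{r=0\}$ the limit has tangent cone $\R^{n-6}\times\cC_\infty$.
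\end{proof}

\end{document}
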